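# 4-Dimensional Topological Quantum Field Theories as $BF$ Theories Coupled to Finite Gauge Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every oriented 4-dimensional TQFT over $\mathbb C$ with a one-dimensional space of states on the 3-sphere is isomorphic to $\mathrm{GL}(4,\mathbb R)$ $BF$ theory with cosmological term, tensored with a finite gauge theory. The finite gauge field is a flat bundle over the frame bundle, and its action is a bordism invariant plus a multiple of the Euler characteristic. Only Atiyah's axioms are used: the TQFT need not be unitary, extended, or known to be semisimple. In particular the result applies to the Crane-Yetter theory of any ribbon fusion category, where the gauge group is determined by the symmetric center. The finite part of the action can be nontrivial, and this disproves a conjecture of Bärenz and Barrett.

## 1. Introduction

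Topological quantum field theories (TQFTs) in 4 dimensions have been built in many ways, but the results tend to coincide. An early instance is due to Baez [Ba]. He showed that $BF$ theory with cosmological constant $\Lambda$, applied to the frame bundle, gives a TQFT $Z_{BF}$ with partition function $y^{\sigma(M)}$. Here $\sigma$ is the signature and, in his conventions, $y=\exp(-36\pi^2 i/\Lambda)$. He then proved that the suitably normalized Crane-Yetter-Broda theory of a category with trivial center is isomorphic to $Z_{BF}$. His argument works for any TQFT with this partition function, and it depends on every space of states being one-dimensional.

Here we ask this of the 3-sphere alone, and call a TQFT *simple* if $\dim Z(S^3)=1$. Our main result, Theorem 4, classifies simple TQFTs up to isomorphism. Each is the tensor product of $Z_{BF}$, for some complex $\Lambda\neq0$, with a finite gauge theory. Its partition function is
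$$Z(M)=y^{\sigma(M)}\lambda^{\chi(M)}\sum_{P}\frac{\omega(M,P)}{|\mathrm{Aut}\,P|},$$
where $P$ runs over fields with a finite gauge group $\Gamma$ and $\omega$ is a bordism invariant of finite order. Baez's theorem is the case $\Gamma=1$, $\lambda=1$. Every unitary TQFT and every once-extended TQFT is a direct sum of simple ones, so these are classified too.

Such a picture has been expected on physical grounds. Lan, Kong and Wen [LKW, LW] argued that topological orders in 3+1 dimensions are finite gauge theories, and Johnson-Freyd [JF] gave a mathematical form of their classification. In those works a category of extended operators is part of the input, whereas Atiyah's axioms supply no such category.

For TQFTs in Atiyah's sense, the closest results are those of Reutter [Re] and of Reutter and Schommer-Pries [RS]. Reutter showed that if the algebras $Z(S^3)$ and $Z(S^1\times S^2)$ are both semisimple, then $Z$ is invariant under stable diffeomorphism, and he computed $Z$ on simply connected manifolds. Reutter and Schommer-Pries constructed finite gauge theories in great generality. They showed that these distinguish any two 4-manifolds with finite fundamental groups that a semisimple theory can distinguish. We show that there are no other semisimple theories, and that the hypothesis on $Z(S^1\times S^2)$ follows from the one on $Z(S^3)$.

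For the Crane-Yetter theory of a category with nontrivial center, Bärenz and Barrett [BB] conjectured a product formula in the modularizable case. Brewis [Br] recently proved it for cyclic pointed categories and their orthogonal sums. We determine the form of the theory for all ribbon fusion categories, and find that the conjecture fails in general.

Our method is to treat vectors in $Z(\#^n S^1\times S^2)$ as functions of $n$ holonomies, and to prove that they really are functions on $\Gamma^n$. Several ingredients are borrowed.

- Obtaining a gauge group from Deligne's theorem is the starting point of [LKW].
- Our Hopf algebra is an analog of the one Crane and Yetter [CY] found on the punctured torus.
- Recovering a finite structure from an exponential bound on dimensions is in the spirit of Freedman, Lovász and Schrijver [FLS].
- McNamara and Wang [MW] used Tannakian reconstruction to show that unitary theories are determined by their partition functions. Our Theorem 3 uses the same idea, with Lemma 6 in place of positivity.

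## 2. $BF$ Theory with a Finite Gauge Field

All manifolds are smooth, compact and oriented. A TQFT is a symmetric monoidal functor $Z\colon 4\mathbf{Cob}\to\mathbf{Vect}$ to complex vector spaces. Recall that $\dim Z(Y)=Z(S^1\times Y)$.

A *marked group* is a group with a chosen central element of order at most 2. Homomorphisms of marked groups must preserve this element. If $M$ is connected and of dimension at least 3, let $\tilde\pi(M)$ be the fundamental group of its oriented frame bundle $\mathrm{Fr}(M)$. It is marked by the class $t$ of a full rotation of the base frame.

Let $(\Gamma,u)$ be a finite marked group. A *field* on $M$ is a principal $\Gamma$-bundle over $\mathrm{Fr}(M)$ whose holonomy around a full rotation of any frame is $u$. For $u=1$ this is an ordinary $\Gamma$-bundle on $M$. For $\Gamma=\{1,u\}$ of order 2 it is a spin structure. On a 4-manifold it is in general a lift of the structure group to $(\mathrm{Spin}(4)\times\Gamma)/\langle(-1,u)\rangle$.

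For connected $M$, isomorphism classes of fields $P$ correspond to conjugacy classes of marked homomorphisms $\rho\colon\tilde\pi(M)\to\Gamma$. Summing over classes $P$ with weight $1/|\mathrm{Aut}\,P|$ is the same as summing over all $\rho$ with weight $1/|\Gamma|$. Fields restrict to boundaries, so closed 4-manifolds with fields define a bordism group $\Omega_4(\Gamma,u)$.

The following is essentially known, and goes back to Dijkgraaf and Witten [DW] and Freed and Quinn [FQ].

**Theorem 1.** *For any $\lambda\in\mathbb C^\times$ and any homomorphism $\alpha\colon\Omega_4(\Gamma,u)\to\mathbb C^\times$, there is a simple TQFT $Z_{\Gamma,u,\lambda,\alpha}$ with partition function*
$$Z(M)=\lambda^{\chi(M)}\sum_P\frac{\alpha(M,P)}{|\mathrm{Aut}\,P|}.\tag{1}$$

Proof - Fields are tangential structures with homotopy fiber $B\Gamma$, and $\lambda^\chi\alpha$ is a character of their unstable bordism group. By [RS], this character is the partition function of an invertible theory $L$ on manifolds with fields, valued in super vector spaces. Also by [RS], summing over fields gives an oriented theory valued in super vector spaces, with partition function (1). Its space of states on $Y$ is the direct sum, over classes of fields $Q$, of the coinvariants of $\mathrm{Aut}\,Q$ on the line $L(Y,Q)$.

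We check that these spaces are even. The central element $u$ is an automorphism of $Q$. Its mapping torus is the boundary of $D^2\times Y$ with the field pulled back from $Y$, since the tangent framing of the circle differs from the constant framing of the disk by one rotation. So $u$ has supertrace 1 on $L(Y,Q)$. If this line is odd, $u$ acts as $-1$ and the coinvariants vanish.

Finally, every field on $S^1\times S^3$ extends over $S^1\times D^4$, so $\dim Z(S^3)=Z(S^1\times S^3)=1$. ∎

Since $B\Gamma$ is of finite type and rationally trivial, $\Omega_4(\Gamma,u)$ is finitely generated of rank one, and the signature is nonzero on it. Choose a class $\xi_0$ of nonzero signature and a number $y$ with $y^{\sigma(\xi_0)}=\alpha(\xi_0)$. Then
$$\alpha=y^\sigma\omega,\tag{2}$$
where $\omega$ factors through the finite group $\Omega_4(\Gamma,u)/\langle\xi_0\rangle$. Any $y\neq0$ arises from some nonzero complex $\Lambda$. Thus (1) is also the partition function of $Z_{BF}\otimes Z_{\Gamma,u,\lambda,\omega}$.

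## 3. Correlation Functions

In this section and the next, $Z$ is an arbitrary simple TQFT. Put $\zeta=Z(S^4)$. The space $Z(S^3)$ is a one-dimensional Frobenius algebra with unit $Z(D^4)$. Hence $\zeta\ne0$ and
$$Z(W\#W')=\zeta^{-1}Z(W)\otimes Z(W').\tag{3}$$

Let $U_n\subset\mathbb R^3$ be a standard handlebody of genus $n$. Rounding corners, put
$$V_n=U_n\times[-1,1]\subset\mathbb R^4,\qquad Y_n=\partial V_n\cong\#^n(S^1\times S^2),\qquad A_n=Z(Y_n).$$
The group $\tilde\pi(V_n)$ is the product of $\langle t\rangle$ with the free group on $x=(x_1,\dots,x_n)$, where $x_i$ runs over the $i$th handle carrying the constant frame. We call its elements *words*. A word may contain $t$.

**Lemma 1.** *Let $W$ be a connected 4-manifold, and let $\gamma^1,\dots,\gamma^k$ be tuples in $\tilde\pi(W)$, of lengths $n_1,\dots,n_k$. There is an orientation-preserving embedding of $V_{n_1}\sqcup\dots\sqcup V_{n_k}$ in the interior of $W$ taking the generators of the $i$th piece to $\gamma^i$, up to conjugation of that tuple. It is unique up to isotopy.*

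Proof - Embeddings of the 0-handles are determined up to isotopy by frames, and moving a 0-handle around a loop of frames conjugates its tuple. Removing the 0-handles does not change $\tilde\pi(W)$. Each 1-handle is a tubular neighborhood of a normally framed arc. By the Smale-Hirsch theorem, regular homotopy classes of framed arcs with fixed ends are homotopy classes of paths in the frame bundle. In dimension 4, a generic immersion of a union of arcs is an embedding, and a generic regular homotopy is an isotopy. ∎

Cut these pieces out of $W$ and feed vectors $f_i\in A_{n_i}$ into the new boundary components. The result is a *correlation function*
$$\langle f_1(\gamma^1)\cdots f_k(\gamma^k)\rangle_W\in Z(\partial W).$$
It does not change when a tuple is conjugated.

When $W=V_n$ and the tuples consist of words, we omit the brackets and obtain an element of $A_n$. In this notation $f(x)=f$. Embeddings can be nested, so by Lemma 1 these expressions can be substituted into one another. It follows that $A_n$ is a commutative algebra, with product $f(x)g(x)$ and unit $Z(V_n)$. Each $m$-tuple $w$ of words gives an algebra homomorphism $A_m\to A_n$, $f\mapsto f(w(x))$, compatibly with composition. We identify $A_0$ with $\mathbb C$ by its unit.

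Next we define integration. Let $M_n=\partial(U_n\times D^2)$, a connected sum of $n$ copies of $M_1=S^1\times S^3$. A diameter of $D^2$ cuts $M_n$ into two copies of $V_n$, which are exchanged by a half turn of $D^2$. The two copies are isotopic, so their generators give the same tuple $z=(z_1,\dots,z_n)$ in $\tilde\pi(M_n)$. Let $r$ be the orientation-reversing involution of $Y_n$ that glues them.

We form connected sums next to the base points. For $f\in A_{m+1}$, define
$$\int f(x,z)\,dz=\langle f(x,z)\rangle_{V_m\#M_1}\in A_m .$$
A connected sum with $W$ can be formed inside an embedded $V_m$. So, with or without further insertions in $W$,
$$\Big\langle \Big(\int f(x,z)\,dz\Big)(\gamma)\Big\rangle_W=\langle f(\gamma,z)\rangle_{W\#M_1}.\tag{4}$$
Hence integration commutes with substitution in the other variables and with multiplication by functions of them, and the order of repeated integrals does not matter. Also $\langle f(z)\rangle_{M_n}=\zeta\int f\,dz$ for $f\in A_n$.

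Finally, let $N$ be closed and connected, and let $\eta$ be an $n$-tuple in $\tilde\pi(N)$. Remove the corresponding $V_n$ from $N$, and identify the boundary of what remains with $Y_n$ using $r$. This 4-manifold defines a vector $s_{N,\eta}\in A_n$. We write $\delta=s_{S^4,1}\in A_1$.

**Lemma 2.** *Let $w$ be a word in $x$.*

*(a) The pairing $(f,g)\mapsto\int fg\,dz$ on $A_n$ is nondegenerate.*

*(b) $\langle f(\gamma,z)\,s_{N,\eta}(z)\rangle_{W\#M_n}=\langle f(\gamma,\eta)\rangle_{W\#N}$.*

*(c) $\int f(x,wz)\,dz=\int f(x,z)\,dz=\int f(x,z^{-1})\,dz$.*

*(d) $\delta(z^{-1})=\delta(z)$, and $\int\delta(w^{-1}z)f(x,z)\,dz=f(x,w)$.*

*(e) $\int 1\,dz=\zeta^{-1}$ for a single variable $z$.*

*(f) $\dim A_n\le C^n$ for some constant $C\geq 1$.*

Proof - (a) Insert $f$ and $g$ in slightly shrunken copies of the two halves of $M_n$. What remains is a cylinder $Y_n\times[0,1]$, and the pairing given by a cylinder is nondegenerate.

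(b) Form the connected sum with $W$ in the first half of $M_n$, and keep the insertion of $f$ away from the second half. Use the second half to insert $s_{N,\eta}$. This replaces $M_n$ by $N$ and $z$ by $\eta$.

(c) The manifold $V_m\#M_1$ is obtained from $V_m$ by removing two balls and identifying their boundaries, and $z$ passes once through the resulting sphere. Drag one ball, with its frame, around a loop representing $w$. This gives a diffeomorphism that fixes the boundary and each $x_i$, and takes $z$ to $wz$. For the second equation, rotate $U_1$ so as to reverse its core. The induced diffeomorphism of $M_1$ can be isotoped to fix a ball, and it takes $z$ to $z^{-1}$ up to a factor of $t$. That factor is harmless by the first equation.

(d) Taking $W=V_m$, $N=S^4$ and $\eta=1$ in (b) gives $\int f(x,z)\delta(z)\,dz=f(x,1)$. The second claim now follows from (c). Also by (c), $\delta(z^{-1})$ and $\delta(z)$ have the same pairing with every element of $A_1$, so they are equal by (a).

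(e) We have $\zeta\int1\,dz=Z(S^1\times S^3)=\dim Z(S^3)=1$.

(f) Let $B\colon S^2\to S^2$ be $S^1\times S^2$ with two balls removed. Then $S^1\times Y_n$ is a composite of $n$ copies of $S^1\times B$, closed off by two copies of $S^1\times D^3$. So $\dim A_n=Z(S^1\times Y_n)$ is a fixed matrix element of the $n$th power of a fixed operator on $Z(S^1\times S^2)$. ∎

The complement of $V_1$ in $S^4$ is $D^2\times S^2$, so inserting $\delta$ performs a surgery. For $c\in\tilde\pi(W)$ we thus have
$$\langle f(\gamma)\,\delta(c)\rangle_W=\langle f(\gamma)\rangle_{W_c},\tag{5}$$
where $W_c$ is obtained by surgery on the circle underlying $c$. The elements $c$ and $ct$ give the two framings of this surgery. The gluing identifies $c$ with the trivial element of $\tilde\pi(S^4\setminus V_1)=\langle t\rangle$. By van Kampen's theorem, $\tilde\pi(W_c)$ is the quotient of $\tilde\pi(W)$ by the normal closure of $c$.

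## 4. The Gauge Group and the Action

We need a criterion for semisimplicity. Its two steps are known; compare [EP] and [Ja].

**Lemma 3.** *Let $\mathcal C$ be an additive, idempotent-complete, $\mathbb C$-linear rigid symmetric monoidal category with $\mathrm{End}(1)=\mathbb C$. Suppose the pairings $\mathrm{tr}(fg)$ between $\mathrm{Hom}(X,X')$ and $\mathrm{Hom}(X',X)$ are nondegenerate. Suppose also that for each $X$ the dimension of $\mathrm{End}(X^{\otimes k})$ is finite and grows at most exponentially in $k$. Then $\mathcal C$ is semisimple abelian.*

Proof - Suppose a nilpotent $f\in\mathrm{End}(X)$ has nonzero trace. Replacing $f$ by its highest power with nonzero trace, we may assume $\mathrm{tr}(f^j)=0$ for all $j\ge2$. For a permutation $\tau$ of $k$ letters, $\mathrm{tr}(\tau\circ f^{\otimes k})$ is the product of the numbers $\mathrm{tr}(f^j)$ over the cycle lengths $j$ of $\tau$. So it is nonzero exactly when $\tau=1$. The $k!$ permutations are therefore linearly independent in $\mathrm{End}(X^{\otimes k})$, which is impossible for large $k$.

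Thus nilpotents have trace zero. The radical of $\mathrm{End}(X)$ then lies in the kernel of the trace pairing, so it vanishes. An additive idempotent-complete category whose endomorphism algebras are finite-dimensional and semisimple is semisimple abelian [Ja, Lemma 2]. ∎

We also use two published theorems.

- *Deligne* [De, 0.5 and 0.6]. Let $\mathcal C$ be a $\mathbb C$-linear abelian rigid symmetric monoidal category with $\mathrm{End}(1)=\mathbb C$, generated by one object. If the lengths of the tensor powers of each object grow at most exponentially, then $\mathcal C$ has an exact faithful symmetric monoidal functor to finite-dimensional super vector spaces.
- *Kostant* [Ko, Theorem 3.3]; see also [AEG, §2.3]. A finite-dimensional cocommutative Hopf superalgebra over $\mathbb C$ is a semidirect product of a group algebra $\mathbb C[\Gamma]$ with the exterior algebra on an odd space $\mathfrak g$ of primitive elements.

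**Lemma 4.** *There are a finite marked group $(\Gamma,u)$, a number $\kappa$ with $\kappa|\Gamma|\zeta=1$, and injective algebra homomorphisms $f\mapsto\hat f$ from $A_n$ to the conjugation-invariant functions on $\Gamma^n$, with the following properties.*

- *Substitution of words becomes substitution of words, with $t=u$.*
- *Integration over a variable becomes $\kappa$ times summation over $\Gamma$.*
- *$\hat\delta$ is $\kappa^{-1}$ times the characteristic function of $1\in\Gamma$.*

Proof - Form a category of integral kernels. It has objects $[n]$ for $n\ge0$, and a morphism $[m]\to[n]$ is an element $f(x;z)\in A_{n+m}$. Composition and tensor product are
$$(f\circ g)(x;x')=\int f(x;z)\,g(z;x')\,dz,\qquad (f\otimes g)(x,x';z,z')=f(x;z)\,g(x';z').$$
Associativity and the interchange law follow from the rules stated after (4).

For an $m$-tuple $w$ of words in $n$ variables, define $K_w\colon[m]\to[n]$ by
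$$K_w(x;z)=\prod_{i=1}^m\delta(w_i(x)^{-1}z_i).$$
By Lemma 2(d), composing with $K_w$ on the left substitutes $w$ for the target variables. The $K_w$ for permutations give the identities and a symmetry. The kernel $\prod_i\delta(x_i^{-1}z_i)$, read as a morphism $[0]\to[2n]$ or $[2n]\to[0]$, makes $[n]$ self-dual, and the resulting trace is $\int f(x;x)\,dx$. The trace pairings are nondegenerate by Lemma 2(a).

Let $\mathcal C$ be the additive and idempotent completion of this category. Nondegeneracy passes to direct sums and summands. A summand $X$ of a sum of $\ell$ objects $[n_i]$ with $n_i\le n$ has $\dim\mathrm{End}(X^{\otimes k})\le(\ell C^n)^{2k}$, by Lemma 2(f). So $\mathcal C$ is semisimple by Lemma 3, and Deligne's theorem gives a faithful symmetric monoidal functor $F$ to super vector spaces. Put $H=F([1])$. Since $A_n=\mathrm{Hom}([0],[n])$, we obtain injections $f\mapsto \hat f$ of $A_n$ into $H^{\otimes n}$.

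The assignment $w\mapsto K_w$ is a symmetric monoidal functor from the category of marked groups $\tilde\pi(V_n)$, whose tensor product is the coproduct. So $H$ is a supercommutative algebra, with product $F(K_{(x_1,x_1)})$, and each $F(K_w)$ is an algebra homomorphism. The words $x_1x_2$, $1$ and $x_1^{-1}$ give a coproduct $\Delta$, a counit and an antipode. The group axioms make $H$ a Hopf superalgebra.

Let $I\in H^*$ be the image of the morphism $[1]\to[0]$ with kernel $1$. Composing with this morphism is integration. By Lemma 2(d) we have $\int\delta((x_1x_2)^{-1}z)\,dx_2=1$, which says that $(\mathrm{id}\otimes I)\Delta(h)=I(h)1$. Thus $\phi I=\phi(1)I$ for every $\phi\in H^*$.

Apply Kostant's theorem to $H^*$, and write $I=\sum_{g\in\Gamma}a_g\,g$ with $a_g$ in the exterior algebra on $\mathfrak g$. Since $\phi I=0$ for all $\phi\in\mathfrak g$, each $a_g$ has top degree. If $\mathfrak g\ne0$ this forces $I(1)=0$, contradicting Lemma 2(e). So $\mathfrak g=0$ and $H$ is the algebra of functions on $\Gamma$. Moreover $I=\kappa\sum_g g$, with $\kappa|\Gamma|=I(1)=\zeta^{-1}$.

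The word $t$ gives an algebra homomorphism $H\to\mathbb C$, that is, an element $u\in\Gamma$. It is central with $u^2=1$, because $t$ has these properties. All words are built from $t$ by the group operations, so each $F(K_w)$ is substitution of $w$ with $t=u$. The identity $\int\delta(x)\delta(x^{-1}z)\,dx=\delta(z)$ says that $I(\hat\delta h)=h(1)$ for all $h\in H$, which determines $\hat\delta$. Finally, $f(zx_1z^{-1},\dots,zx_nz^{-1})=f(x)$ in $A_{n+1}$ by Lemma 1, so $\hat f$ is conjugation-invariant. ∎

To find the action, let $W$ be a connected 4-manifold, possibly with boundary, and let $\gamma$ be an $n$-tuple in $\tilde\pi(W)$. By Lemma 2(a) there is a unique *density* $p_{W,\gamma}\in A_n\otimes Z(\partial W)$ with
$$\langle f(\gamma)\rangle_W=\int f\,p_{W,\gamma}\,dx\qquad\text{for all }f\in A_n.$$
For closed $N$, Lemma 2(b) gives $p_{N,\eta}=\zeta s_{N,\eta}$. Pairing both sides with an arbitrary $f$ proves each of the following identities:
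$$\begin{aligned}
p_{W,\gamma}(x)&=\textstyle\int p_{W,(\gamma,\eta)}(x,z)\,dz, &&\text{(i)}\\
p_{W,(\gamma,w(\gamma))}(x,z)&=p_{W,\gamma}(x)\,\delta(w(x)^{-1}z), &&\text{(ii)}\\
p_{W\#N,(\gamma,\eta)}(x,z)&=\zeta^{-1}p_{W,\gamma}(x)\,p_{N,\eta}(z)\quad(N\text{ closed}), &&\text{(iii)}\\
p_{W_c,\gamma}(x)&=p_{W,\gamma}(x)\,\delta(w(x))\quad(c=w(\gamma)). &&\text{(iv)}
\end{aligned}$$
Here (ii) uses Lemma 2(d), (iii) uses Lemma 2(b) and (4), and (iv) uses (5).

If $w(\gamma)=1$, then inserting $\delta(w(\gamma))$ is the same as inserting $\delta(1)$, so $p_{W,\gamma}\,\delta(w)=p_{W,\gamma}\,\delta(1)$. Hence $\hat p_{W,\gamma}(g)=0$ unless $w(g)=1$.

Suppose now that $\gamma$ and $t$ generate $\tilde\pi(W)$. Then $\hat p_{W,\gamma}$ is supported on the tuples $\rho(\gamma)$, where $\rho\colon\tilde\pi(W)\to\Gamma$ is a marked homomorphism. Fix $\lambda$ with $\lambda^2=\kappa^{-1}$, and define
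$$\alpha(W,\rho)=|\Gamma|\,\lambda^{-\chi(W)}\,\kappa^n\,\hat p_{W,\gamma}(\rho(\gamma))\in Z(\partial W).$$
By (ii), adding a redundant generator does not change this vector. Comparing two generating tuples with their concatenation, we see that it is independent of $\gamma$. By conjugation invariance it depends only on the field $P$ defined by $\rho$, so we also write it as $\alpha(W,P)$.

An arbitrary $n$-tuple $\gamma$ can be extended to a generating one. So (i) gives
$$\kappa^n\,\hat p_{W,\gamma}(g)=\frac{\lambda^{\chi(W)}}{|\Gamma|}\sum_{\rho\,:\,\rho(\gamma)=g}\alpha(W,\rho).\tag{6}$$
For $n=0$ this reads
$$Z(W)=\lambda^{\chi(W)}\sum_P\frac{\alpha(W,P)}{|\mathrm{Aut}\,P|}.\tag{7}$$

**Lemma 5.** *We have $\alpha(S^4)=1$, and $\alpha(W\#N)=\alpha(W)\alpha(N)$ for any fields on $W$ and on a closed connected $N$. The vector $\alpha(W,P)$ depends only on the bordism class of $(W,P)$ relative to the boundary.*

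Proof - The density of $S^4$ with the empty tuple and the density of $M_1$ with the tuple $z$ both equal $\zeta$. Since $\kappa|\Gamma|\zeta=1$, it follows that $\alpha(S^4)=1$ and that $\alpha(M_1,\rho)=1$ for all $\rho$. Multiplicativity follows from (iii), since $\chi(W\#N)=\chi(W)+\chi(N)-2$ and $\lambda^2=|\Gamma|\zeta$.

Consider a 5-dimensional bordism with a field, relative to the boundary, between connected manifolds $W$ and $W'$. We may take it to be connected. It then has a handle decomposition with handles of index 1, 2, 3 and 4 only, in that order. The middle level is reached from $W$ by 1-handles and 2-handles, and from $W'$ in the same way. So it suffices to treat these two kinds of handle.

A 1-handle replaces $W$ by $W\#M_1$, which does not change $\alpha$. A 2-handle replaces $W$ by some $W_c$. The fields on $W$ and $W_c$ agree away from the surgery, and $c$ is trivial in $\tilde\pi(W_c)$, so $\rho(c)=1$. By (iv) the value of $\hat p$ is multiplied by $\hat\delta(1)=\lambda^2$. The Euler characteristic increases by 2, so again $\alpha$ is unchanged. ∎

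Every class in $\Omega_4(\Gamma,u)$ has a connected representative, and connected sum represents addition. So on closed manifolds $\alpha$ defines a homomorphism $\Omega_4(\Gamma,u)\to\mathbb C^\times$. Together with (7), this proves:

**Theorem 2.** *The partition function of every simple TQFT has the form (1).*

## 5. The Isomorphism Theorem

The vectors $Z(W)$ need no longer span the spaces of states, so the argument of [Ba] cannot be used to pass from partition functions to TQFTs. We use the following instead.

**Lemma 6.** *Let $Z$ be simple, and let $v\in Z(Y)$ be a linear combination of vectors $Z(W)$ with $\partial W=Y$. If $Z(N)v=0$ for every cobordism $N\colon Y\to\emptyset$, then $v=0$.*

Proof - We may assume $Y\ne\emptyset$. By (3) we can write $v=\sum_ic_iZ(W_i)$ with each $W_i$ connected. By (7), $v$ is the sum, over isomorphism classes of fields $Q$ on $Y$, of the vectors
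$$v_Q=\sum_ic_i\,\lambda^{\chi(W_i)}\sum_{P\,:\,P|_Y\cong Q}\frac{\alpha(W_i,P)}{|\mathrm{Aut}\,P|}.$$
Fix a $Q$ for which this sum has a term, and let $(W,P_0)$ be the manifold and field in one such term. Let $(N,R)$ be $(W,P_0)$ with its orientation reversed. Let $\rho_R\colon\tilde\pi(N)\to\Gamma$ be the holonomy of $R$, and let $\gamma$ be an $n$-tuple generating $\tilde\pi(N)$. Put
$$h=\sum_ic_i\,p_{W_i\cup N,\gamma}\in A_n.$$

We first show that $h=0$. Each $p_{W_i\cup N,\gamma}$ is a multiple of the vector defined by a 4-manifold bounding $Y_n$, and the product in $A_n$ is given by a cobordism. So every power $h^k$, $k\ge0$, is a linear combination of such vectors. Therefore
$$\int h^{k+1}dx=\sum_ic_i\,\langle h^k(\gamma)\rangle_{W_i\cup N}$$
is a linear combination of numbers $Z(N')v$, where $N'$ is $N$ with $V_n$ replaced by some other manifold. These numbers vanish by hypothesis. So all positive power sums of the values of $\hat h$ vanish, and $\hat h=0$.

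Evaluating $\hat h$ at $\rho_R(\gamma)$ by (6), we obtain
$$\sum_ic_i\,\lambda^{\chi(W_i)}\sum_\rho\alpha(W_i\cup N,\rho)=0,\tag{8}$$
where $\rho$ runs over the extensions of $\rho_R$ to $W_i\cup N$. These correspond to isomorphism classes of pairs $(P,\varphi)$, with $P$ a field on $W_i$ and $\varphi\colon P|_Y\to R|_Y$ an isomorphism. The group $\mathrm{Aut}\,P$ acts freely on the set of such $\varphi$. So each $P$ with $P|_Y\cong Q$ accounts for $|\mathrm{Aut}\,Q|/|\mathrm{Aut}\,P|$ terms.

Fix a pair $(P,\varphi)$. Any two fillings of $(Y,Q)$ differ by a closed bordism class. So $(W_i,P)$ is bordant relative to the boundary to the connected sum of $(W,P_0)$ with a closed manifold, of class $\xi$ say. By Lemma 5,
$$\alpha(W_i,P)=\alpha(\xi)\,\alpha(W,P_0),\qquad \alpha(W_i\cup N,\rho)=\alpha(\xi)\,\alpha(W\cup N,P_0\cup R).$$
Now multiply (8) by the vector $\alpha(W,P_0)/\alpha(W\cup N,P_0\cup R)$. Each term $\alpha(W_i\cup N,\rho)$ becomes $\alpha(W_i,P)$, and we obtain $|\mathrm{Aut}\,Q|\,v_Q=0$. ∎

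**Theorem 3.** *If two simple TQFTs $Z$ and $Z'$ agree on all closed 4-manifolds, there is a monoidal natural isomorphism $Z\to Z'$.*

Proof - Call a formal linear combination $f$ of cobordisms $Y\to Y'$ *negligible* if the partition function vanishes on the trace of $gf$ for every cobordism $g\colon Y'\to Y$. This notion is the same for $Z$ and $Z'$. By Lemma 6 applied to $\overline Y\sqcup Y'$, the negligible combinations are exactly those killed by $Z$, and also exactly those killed by $Z'$.

Linearize $4\mathbf{Cob}$, divide by the negligible morphisms, and let $\mathcal T$ be the additive and idempotent completion. Both $Z$ and $Z'$ induce faithful symmetric monoidal functors $\mathcal T\to\mathbf{Vect}$. The trace pairings in $\mathcal T$ are nondegenerate by construction, and $\dim\mathrm{End}(X^{\otimes k})\le(\dim Z(X))^{2k}$. So $\mathcal T$ is semisimple by Lemma 3. It is thus a Tannakian category with two fiber functors, $Z$ and $Z'$.

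The monoidal isomorphisms between two fiber functors form a torsor under an affine group scheme, and so are represented by a nonzero commutative $\mathbb C$-algebra [DM, Theorem 3.2]. This algebra is spanned by the matrix coefficients of the universal isomorphisms $Z(Y)\to Z'(Y)$. There are countably many closed 3-manifolds, so it has countable dimension. Its quotient by a maximal ideal is a field of countable dimension over $\mathbb C$, which must be $\mathbb C$. The resulting $\mathbb C$-point is the desired isomorphism. ∎

We can now state the main result. Its uniqueness part is an instance of a theorem in [RS]. We include a proof because we need it in the next section.

**Theorem 4.** *Every simple TQFT $Z$ is isomorphic to some $Z_{\Gamma,u,\lambda,\alpha}$. Writing $\alpha=y^\sigma\omega$ with $\omega$ of finite order, there is a monoidal natural isomorphism*
$$Z\cong Z_{BF}\otimes Z_{\Gamma,u,\lambda,\omega}.$$
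*The marked group $(\Gamma,u)$ is unique up to isomorphism, and $\lambda$ is unique up to sign. Once $\lambda$ is chosen, $\alpha$ is unique up to automorphisms of $(\Gamma,u)$.*

Proof - Both isomorphisms follow from Theorems 1, 2 and 3 and equation (2).

For uniqueness, let $X$ be built from $D^4$ with 1-handles and 2-handles, and consider its double $DX=\partial(X\times[0,1])$. The inclusion of $DX$ in $X\times[0,1]$ is an isomorphism on $\tilde\pi$, so every field on $DX$ bounds. Thus
$$Z(DX)=\lambda^{2\chi(X)}\,|\Gamma|^{-1}\,|\mathrm{Hom}(\tilde\pi(X),\Gamma)|,\tag{9}$$
where we count marked homomorphisms. Taking $X=D^4$ and $X=S^2\times D^2$ gives $\lambda^2/|\Gamma|$ and $\lambda^4/|\Gamma|$. These determine $\lambda^2$ and $|\Gamma|$.

Suppose the 2-handles in a Kirby diagram of $X$ are attached along elements $r_j(x)$ of the free group, with framings $n_j$. Then $\tilde\pi(X)$ is the quotient of the group of words by the relations
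$$r_j(x)\,t^{n_j}=1.\tag{10}$$
Indeed, the spin structure inherited from $D^4$ extends over a 2-handle exactly when its framing is even. So every finite marked group occurs as some $\tilde\pi(X)$, and (9) determines the number of homomorphisms from it to $\Gamma$.

Following Lovász [Lo], we sort these homomorphisms by their kernels. By induction on the order of the source, the numbers of injective homomorphisms are determined as well. Any two candidates for $(\Gamma,u)$ therefore embed in each other, and are isomorphic.

Finally let $\xi\in\Omega_4(\Gamma,u)$. By adding copies of $M_1$ and doing surgeries, we can represent $\xi$ by a connected $(M,\rho)$ with $\rho$ an isomorphism. Further surgeries kill any given normal subgroup $S\subseteq\Gamma$. The partition function of the resulting manifold determines $\sum_\varphi\alpha(\varphi_*\xi)$, where $\varphi$ runs over the marked endomorphisms of $\Gamma$ that kill $S$. Möbius inversion over $S$ gives the same sum over automorphisms. By linear independence of characters, this determines the orbit of $\alpha$. ∎

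The sign ambiguity in $\lambda$ is unavoidable: since $\chi\equiv\sigma$ mod 2, the data $(-\lambda,(-1)^\sigma\alpha)$ give the same theory.

**Corollary.** *If the algebra $Z(S^3)$ of a TQFT is semisimple, then $Z$ is a finite direct sum of theories $Z_{\Gamma,u,\lambda,\alpha}$, and the algebra $Z(S^1\times S^2)$ is semisimple.*

Proof - By Sawin [Sa, Theorem 1], a direct sum decomposition of the algebra $Z(S^3)$ gives one of $Z$. So $Z$ is a sum of simple theories, and Theorem 4 applies to each. For a simple theory, $A_1$ is a subalgebra of the functions on $\Gamma$ by Lemma 4. ∎

The hypothesis holds for all unitary and all once-extended theories [Re]. Reutter also showed that when both algebras are semisimple, $Z$ agrees on homeomorphic closed oriented 4-manifolds. So a complex TQFT can detect exotic smooth structures on such manifolds only if $Z(S^3)$ contains a nonzero nilpotent.

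## 6. Relation to the Crane-Yetter-Broda Theory

Let $\mathbf K$ be any ribbon fusion category over $\mathbb C$, and let $D$ be the sum of the squares of the quantum dimensions of its simple objects. It defines a TQFT $Z_{CY}$ [CKY, CGHP], which we normalize so that $Z_{CY}(S^4)=D$.

All we need is the formula of Bärenz and Barrett [BB] for its partition function. Suppose $M$ has one 0-handle, one 4-handle, $h_3$ 3-handles and Kirby diagram $L$. Then
$$Z_{CY}(M)=D^{1-h_3}\langle L\rangle.\tag{11}$$
To compute $\langle L\rangle$, label the 2-handles by simple objects. At each dotted circle, project the tensor product of the strands passing through it onto its trivial isotypic summand. Then evaluate the diagram, and sum over labels, weighted by the product of their quantum dimensions. (In [BB] the projection is written as a loop in a modular category containing $\mathbf K$.)

The center $\mathbf K'$ is the full subcategory of objects that braid trivially with everything. By Deligne [De] it is the category of representations of a finite group $\Gamma_0$, with the symmetry possibly modified by signs. The quantum dimension of a simple object is its ordinary dimension up to sign. The twist is a monoidal automorphism of the identity of $\mathbf K'$ with square 1, so it is the action of a central element $u_0$ with $u_0^2=1$.

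**Theorem 5.** *For every ribbon fusion category there are $\Lambda$ and a character $\omega$ of finite order such that*
$$Z_{CY}\cong Z_{BF}\otimes Z_{\Gamma_0,u_0,\lambda,\omega},\qquad\lambda^2=D\,|\Gamma_0|.$$

Proof - By (11), $Z_{CY}(S^1\times S^3)=1$. So $Z_{CY}$ is simple and Theorem 4 applies. It remains to identify the marked group and $\lambda^2$.

Let $X$ be as in the proof of Theorem 4, with $h_1$ 1-handles and $h_2$ 2-handles. A diagram of $DX$ is obtained by adding a 0-framed meridian to each 2-handle, together with $h_1$ 3-handles and a 4-handle [GS, §4.6]. Summing over the label of a meridian multiplies the encircled strand by $D$ if its label lies in $\mathbf K'$, and by zero otherwise [Mu, Lemma 2.13]. So $Z_{CY}(DX)$ is $D^{\chi(X)}$ times the evaluation of the diagram of $X$ in $\mathbf K'$.

In $\mathbf K'$, the projection at the $i$th dotted circle is the average of the action of $g_i\in\Gamma_0$, and crossings can be changed freely. With notation as in (10), the $j$th 2-handle therefore contributes
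$$\sum_{V}\dim V\;\mathrm{tr}_V\big(r_j(g)\,u_0^{n_j}\big),$$
where $V$ runs over the irreducible representations of $\Gamma_0$. Here the dimension and trace are the ordinary ones, since the sign in the quantum dimension cancels the same sign in the quantum trace. This sum is $|\Gamma_0|$ if $r_j(g)u_0^{n_j}=1$, and zero otherwise. Hence
$$Z_{CY}(DX)=(D|\Gamma_0|)^{\chi(X)}\,|\Gamma_0|^{-1}\,|\mathrm{Hom}(\tilde\pi(X),\Gamma_0)|.$$
This has the form (9), and we saw that these values determine $\lambda^2$ and the marked group. ∎

When the center is trivial, we recover Baez's theorem after removing the factor $D^{\chi/2}$. When $u_0=1$, the bordism group is $\mathbb Z\oplus H_4(\Gamma_0;\mathbb Z)$. Then $Z_{CY}$ is an invertible theory tensored with the Dijkgraaf-Witten theory of a class in $H^4(\Gamma_0;\mathbb C^\times)$.

Bärenz and Barrett conjectured that for modularizable $\mathbf K$, the invariant is the product of the invariants of $\mathbf K'$ and of the modularization [BB, Conjecture 8.1]. This would make the cohomology class trivial. Our counterexample is an order-3 relative of the anomalous semion models of [CBVF], and of Drinfeld's unpublished example of a category with no minimal modular extension.

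Let $\Gamma=\mathbb F_3^4$, with its standard symplectic form $(\,,\,)$. Let $E$ be the Heisenberg group, the central extension of $\Gamma$ by $\mathbb F_3$ whose commutator is this form. Put $q=e^{2\pi i/3}$, and say that a representation of $E$ has degree $b\in\mathbb F_3$ if the generator of the center acts as $q^b$.

Let $\mathbf K$ be $\mathrm{Rep}\,E$, with the braiding between degrees $b$ and $b'$ multiplied by $q^{bb'}$, and with twist $q^{b^2}$ in degree $b$. This is a ribbon fusion category with $D=3|\Gamma|$. Its center is $\mathrm{Rep}\,\Gamma$ with trivial twist, so it is modularizable.

**Theorem 6.** *For this category $Z_{CY}(T^4)=82161$, while the conjectured product is $3^{12}=531441$.*

Proof - The standard handle decomposition of $T^4$ has four 1-handles, four 3-handles, and six 2-handles attached along the commutators $[x_i,x_k]$. The linking matrix of the 2-handles is the intersection form. As a quadratic form in $b=(b_{ik})_{i<k}$ it is $\pm2\,\mathrm{Pf}(b)$, where
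$$\mathrm{Pf}(b)=b_{12}b_{34}-b_{13}b_{24}+b_{14}b_{23}.$$

Fix the degrees $b_{ik}$ of the six labels. The modified braiding and twist multiply the evaluation in $\mathrm{Rep}\,E$ by $q^{\pm2\mathrm{Pf}(b)}$. Write the four projections as averages over $E$. Commutators in $E$ are central, and the squares of the dimensions of the irreducible representations of each degree add up to $|\Gamma|$. So (11) gives
$$Z_{CY}(T^4)=(3|\Gamma|)^{-3}\,|\Gamma|^{6-4}\sum_{g\in\Gamma^4}\ \sum_{b\in\mathbb F_3^6}q^{\pm2\mathrm{Pf}(b)+\sum_{i<k}b_{ik}(g_i,g_k)}.$$

The sum over $b$ is a product of three sums in two variables. It equals $27$ times $q$ to the power $\pm\mathrm{Pf}\big((g_i,g_k)\big)$. This Pfaffian is $\pm\det g$, where we regard $g$ as a $4\times4$ matrix over $\mathbb F_3$. Since $q+q^{-1}=-1$ and $|\mathrm{SL}_4(\mathbb F_3)|=12130560$, we obtain
$$Z_{CY}(T^4)=3^{-4}\sum_gq^{\pm\det g}=3^{-4}\big(3^{16}-3\,|\mathrm{SL}_4(\mathbb F_3)|\big)=82161.$$

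The same calculation with all $b_{ik}=0$ and $D=|\Gamma|$ gives $|\Gamma|^3=3^{12}$ for the center. The modularization gives 1, because $\chi(T^4)=\sigma(T^4)=0$. ∎

The alternative normalization used in [BB] multiplies each invariant by $D^{1-\chi}$. This does not rescue the conjecture, since $D$ is the product of the corresponding numbers for the center and the modularization.

## 7. Conclusions

The agreement between $BF$ theory and the Crane-Yetter-Broda theory is one case of a general fact: Atiyah's axioms leave a simple 4-dimensional theory no freedom beyond a finite marked group, a bordism invariant and an Euler term. Dimension 4 enters in two ways. Graphs cannot knot, so correlation functions depend only on holonomies. And every bordism between connected 4-manifolds can be built from connected sums with $S^1\times S^3$, surgeries on circles, and their inverses.

We have proved nothing about theories in which $Z(S^3)$ contains nilpotents. By the Corollary, these are the only oriented theories with values in complex vector spaces that remain to be classified. Our proof also uses characteristic zero, and Lemma 2(f) uses the fact that the spaces of states are ordinary rather than super vector spaces.

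Theorem 5 identifies the gauge group of a Crane-Yetter theory, but gives no algebraic formula for $\omega$. In the modularizable case we expect $\omega$ to be the obstruction in $H^4(\Gamma_0;\mathbb C^\times)$ of Etingof, Nikshych and Ostrik [ENO], though we have not proved this. Finally, our isomorphisms concern only 3-manifolds and the cobordisms between them. They do not settle the conjecture in [Ba] comparing $BF$ theory and the Crane-Yetter-Broda theory as extended TQFTs.

## References

[AEG] N. Andruskiewitsch, P. Etingof and S. Gelaki, Triangular Hopf algebras with the Chevalley property, *Michigan Math. J.* 49 (2001).

[Ba] J. Baez, Four-dimensional $BF$ theory as a topological quantum field theory, *Lett. Math. Phys.* 38 (1996), arXiv:q-alg/9507006.

[BB] M. Bärenz and J. Barrett, Dichromatic state sum models for four-manifolds from pivotal functors, *Comm. Math. Phys.* 360 (2018), arXiv:1601.03580.

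[Br] L. H. Brewis, Torsion, quadratic refinements and covers in four-dimensional gauge theory II: Crane-Yetter invariants of pointed categories and torsion backgrounds, arXiv:2612.04424.

[CBVF] X. Chen, F. Burnell, A. Vishwanath and L. Fidkowski, Anomalous symmetry fractionalization and surface topological order, *Phys. Rev. X* 5 (2015).

[CGHP] F. Costantino, N. Geer, B. Haïoun and B. Patureau-Mirand, Skein (3+1)-TQFTs from non-semisimple ribbon categories, *SIGMA* (2026), 034, arXiv:2306.03225.

[CKY] L. Crane, L. Kauffman and D. Yetter, State-sum invariants of 4-manifolds, *J. Knot Theory Ramifications* 6 (1997).

[CY] L. Crane and D. Yetter, On algebraic structures implicit in topological quantum field theories, *J. Knot Theory Ramifications* 8 (1999).

[De] P. Deligne, Catégories tensorielles, *Moscow Math. J.* 2 (2002).

[DM] P. Deligne and J. Milne, Tannakian categories, in Lecture Notes in Math. 900, Springer, 1982.

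[DW] R. Dijkgraaf and E. Witten, Topological gauge theories and group cohomology, *Comm. Math. Phys.* 129 (1990).

[ENO] P. Etingof, D. Nikshych and V. Ostrik, Fusion categories and homotopy theory, *Quantum Topol.* 1 (2010).

[EP] P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, preprint, 2024.

[FLS] M. Freedman, L. Lovász and A. Schrijver, Reflection positivity, rank connectivity, and homomorphism of graphs, *J. Amer. Math. Soc.* 20 (2007).

[FQ] D. Freed and F. Quinn, Chern-Simons theory with finite gauge group, *Comm. Math. Phys.* 156 (1993).

[GS] R. Gompf and A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[Ja] U. Jannsen, Motives, numerical equivalence, and semi-simplicity, *Invent. Math.* 107 (1992).

[JF] T. Johnson-Freyd, On the classification of topological orders, arXiv:2003.06663.

[Ko] B. Kostant, Graded manifolds, graded Lie theory, and prequantization, in Lecture Notes in Math. 570, Springer, 1977.

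[LKW] T. Lan, L. Kong and X.-G. Wen, A classification of 3+1D bosonic topological orders (I), arXiv:1704.04221.

[Lo] L. Lovász, Operations with structures, *Acta Math. Acad. Sci. Hungar.* 18 (1967).

[LW] T. Lan and X.-G. Wen, A classification of 3+1D bosonic topological orders (II), arXiv:1801.08530.

[Mu] M. Müger, On the structure of modular categories, *Proc. London Math. Soc.* 87 (2003).

[MW] J. McNamara and Z. Wang, Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories, arXiv:2607.01322.

[Re] D. Reutter, Semisimple 4-dimensional topological field theories cannot detect exotic smooth structure, arXiv:2001.02288.

[RS] D. Reutter and C. Schommer-Pries, Semisimple field theories detect stable diffeomorphism, arXiv:2206.10031.

[Sa] S. Sawin, Direct sum decompositions and indecomposable TQFTs, *J. Math. Phys.* 36 (1995).
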